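\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gal}{\mathrm{Gal}}
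\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Norm}{\mathrm{Norm}}

\title[Tate--Shafarevich groups of twists]{On the Tate--Shafarevich groups of the twists \\ of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a non-zero abelian variety over a number field $K$.
We prove that every finite abelian $2$-group embeds into the Tate--Shafarevich groups of infinitely many quadratic twists of $A$.
In particular, the $2$-torsion of these groups is unbounded; in dimension greater than one this was known only under further hypotheses on $A$.
More generally, for every prime $\ell$ we prove the corresponding statement for $\ell$-groups and twists by characters of order $\ell$.
As an application, every finite abelian $\ell$-group embeds into $\Sha(A/L)$ for infinitely many cyclic extensions $L/K$ of degree $\ell$.
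\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $A$ be a non-zero abelian variety over a number field $K$ and let $\Sha(A/K)$ be its Tate--Shafarevich group.
Cassels \cite{Cas} showed that this group can be arbitrarily large as $A$ ranges over the elliptic curves over $\Q$.
B\"olling \cite{Bol} showed that it is enough to range over the quadratic twists of a single such curve, the growth taking place in the $2$-torsion.
This raises the question of whether, for every $A$ and $K$, the groups $\Sha(A^{d}/K)[2]$ attached to the quadratic twists $A^{d}$ are of unbounded order.

The following is known.
For each $g \geq 1$, Flynn \cite{Fly} found an absolutely simple Jacobian of dimension $g$ over $\Q$ for which the answer is positive.
The recent preprint \cite{Gro} gives a positive answer in three cases: for all elliptic curves over number fields, for principally polarised abelian varieties satisfying additional hypotheses,
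and when the Weil pairing is non-trivial on $A(K)[2] \times A^{\vee}(K)[2]$.
Smith \cite{Smi1,Smi2} determined the distribution of $\ell^{\infty}$-Selmer groups in families of twists of prime degree $\ell$,
subject to technical conditions on the Galois module $A[\ell^{\infty}]$.
When these conditions hold (for instance, for $\ell=2$ and elliptic curves over $\Q$ without rational $2$-torsion), his results give far more than unboundedness.

There is a parallel question in which one extends the base field instead of twisting.
Following work of Clark and Sharif \cite{CS}, Creutz \cite{Cre} and \v{C}esnavi\v{c}ius \cite{Ces},
Ouyang and Xie \cite{OX} proved that $\Sha(A/L)[\ell]$ is unbounded as $L$ ranges over the cyclic extensions of $K$ of degree $\ell$.
This does not answer the question for twists, because the isogeny relating $A \times A^{d}$ to the Weil restriction of $A$ from $K(\sqrt{d})$ has degree a power of $2$.

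The purpose of this article is to answer the question for all $A$ and $K$, in a stronger form.
We show that \emph{every finite abelian $2$-group is a subgroup of $\Sha(A^{d}/K)$ for infinitely many quadratic twists $A^{d}$} (Corollary \ref{cor:quadratic}).
Nothing is assumed about the polarisations, endomorphisms or torsion of $A$, and we do not assume that Tate--Shafarevich groups are finite.
Our main result, Theorem \ref{thm:main}, treats twists by characters of any prime order $\ell$.
It implies that every finite abelian $\ell$-group embeds into $\Sha(A/L)$ for infinitely many cyclic extensions $L/K$ of degree $\ell$ (Corollary \ref{cor:cyclic}).
Thus, over number fields, the exponent is unbounded in the setting of Ouyang and Xie, and not only the $\ell$-rank.

The characters that we construct depend on $A$ only through a division field and a finite set of places.
Hence one character can serve for any finite collection of abelian varieties.
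For example, given finitely many elliptic curves over $K$ and an integer $N$, there is a single $d$ such that each of the twists by $d$
has an everywhere locally soluble torsor of order $2^{N}$.

Let us outline the proof.
Over a division field $F$ of $A$, we start from Kummer classes and try to lift them to cocycles with values in a module of large exponent, twisted by a character $\chi$.
By means of a presentation of the relevant pro-$\ell$ Galois group, this becomes the problem of finding a large kernel for a certain matrix that depends on $\chi$.
We let $\chi$ vary over a grid of characters.
Residue symbols over one large auxiliary field determine the terms of highest order in this dependence, and we have no control over the other terms.
However, a suitable choice of the former forces the matrix to have the required shape at some point of the grid, whatever the latter may be.
Finally, global reciprocity shows that the resulting elements of the Tate--Shafarevich group have the expected order.

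Several of these ideas have earlier sources.
Grids of twists, and the use of a random term of highest order to overcome unknown terms of lower order, are due to Smith \cite{Smi1}.
The residue symbols between a prime and its own conjugates (the `spins' of \cite{FIMR}) are handled by a version of a pigeonhole argument
from the proof of Shafarevich's theorem on solvable Galois groups.
Our use of Chevalley's theorem to remove obstructions is modelled on the shrinking procedure in the same proof (see \cite[Chapter IX]{NSW}).
Because we only ask for a subgroup, we can discard most of our classes at each step, and it is this that removes the need for hypotheses on $A$.

\subsection*{Notation and conventions}
All cohomology is continuous, and vectors are column vectors unless we say otherwise.
A prime $\ell$ and a positive integer $N$ are fixed in \S\S \ref{sec:algebra}--\ref{sec:sha}. We use the following notation:

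\medskip

\begin{tabular}{ll}
$\zeta$ & a primitive $\ell$-th root of unity in $\overline{\Q}_{\ell}$\\
$\cO$, $\lambda$ & the ring $\Z_{\ell}[\zeta]$ and its uniformiser $\zeta-1$\\
$R$ & the ring $\cO/\lambda^{N+1}$\\
$\overline{u}$ & the reduction of $u$ modulo $\lambda$\\
$\one$, $J$ & the vector and the square matrix with all entries equal to $1$\\
$G_{K}$ & the absolute Galois group of a field $K$\\
$R(\chi)$ & the module $R$ with action via a character $\chi$ with values in $\langle \zeta \rangle$\\
$\cor_{F/K}$ & corestriction from $G_{F}$ to $G_{K}$\\
$A^{\vee}$ & the dual of an abelian variety $A$
\end{tabular}

\medskip
\noindent
Since $R$ is a local Artinian principal ideal ring, a free submodule $W$ of $R^{n}$ is a direct summand.
Its image $\overline{W}$ in $\F_{\ell}^{n}$ has dimension equal to the rank of $W$, and every subspace of $\overline{W}$ is the image of a free submodule of $W$.
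Moreover, the common kernel of $e$ linear forms on $W$ contains a free submodule of rank at least $\mathrm{rank}(W)-e$.

\section{Algebraic preliminaries}\label{sec:algebra}

\subsection{Functions on grids}
Let $Q_{1}, \dots, Q_{k}$ be finite sets.
A subset of $Q_{1} \times \dots \times Q_{k}$ is a \emph{cylinder intersection} if it is of the form $Y_{1} \cap \dots \cap Y_{k}$,
where membership of $Y_{i}$ does not depend on the $i$-th coordinate.

\begin{lemma}\label{lem:grid}
Let $k \geq 1$, let $\delta>0$ and let $V$ be a non-empty finite set.
If $m$ is sufficiently large and $|Q_{i}|=m$ for all $i$, then there is a function $b: Q_{1} \times \dots \times Q_{k} \rightarrow V$
such that $b(Y)=V$ for every cylinder intersection $Y$ with $|Y| \geq \delta m^{k}$.
\end{lemma}

\begin{proof}
There are at most $2^{km^{k-1}}$ cylinder intersections. Hence a function chosen uniformly at random fails with probability at most
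$2^{km^{k-1}} |V| (1-|V|^{-1})^{\delta m^{k}}$, which tends to $0$ as $m \rightarrow \infty$.
\end{proof}

\subsection{Matrices over group algebras}\label{subsec:matrices}
Let $\Gamma$ be a finite group of order $h$ and let $\omega: \Gamma \rightarrow \F_{\ell}^{\times}$ be a homomorphism.
We equip $\F_{\ell}[\Gamma]$ with the linear involution given by $g^{*} = \omega(g)g^{-1}$.
For a matrix $Z$ over $\F_{\ell}[\Gamma]$ we define $Z^{*}$ by $(Z^{*})_{ij} = (Z_{ji})^{*}$.
We call a square matrix $Z$ \emph{hermitian} if $Z^{*}=Z$ and \emph{hollow} if its diagonal entries vanish.

\begin{lemma}\label{lem:isotropic}
Let $U \subset \F_{\ell}^{n}$ be a subspace of dimension at least $(2h+1)t$ and let $o: U \rightarrow \F_{\ell}[\Gamma]^{n}$ be linear.
Then there is a subspace $U' \subset U$ of dimension $t$ such that $u'^{\top} o(u)=0$ for all $u,u' \in U'$.
\end{lemma}

\begin{proof}
The coefficients of $u'^{\top}o(u)$ are $h$ bilinear forms on $U$. Suppose that they vanish on a subspace $U_{i}$ of dimension $i<t$.
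The vectors that are orthogonal to $U_{i}$ on both sides for all these forms make up a subspace of codimension at most $2hi$ that contains $U_{i}$.
A complement of $U_{i}$ in this subspace has dimension greater than $2h$.
By Chevalley's theorem it contains a non-zero common zero of the $h$ associated quadratic forms, and we adjoin this vector to $U_{i}$.
\end{proof}

\begin{lemma}\label{lem:correction}
Let $U \subset \F_{\ell}^{n}$ be a subspace with $\one^{\top} U=0$ and let $\varepsilon = \pm 1$.
Let $o: U \rightarrow \F_{\ell}[\Gamma]^{n}$ be a linear map such that $u'^{\top} o(u)=0$ for all $u,u' \in U$.
For $Z \in M_{n}(\F_{\ell}[\Gamma])$ put $o_{Z}(u) := o(u) + (Z+\varepsilon Z^{*})u$.
\begin{enumerate}
\item[(i)] There is a hollow matrix $Z$ such that $o_{Z}$ vanishes on a subspace of $U$ of codimension at most $h$.
\item[(ii)] If $\dim U$ is even, then there is a hollow matrix $Z$ such that $u'^{\top}o_{Z}(u)$ is a non-degenerate $\F_{\ell}$-valued bilinear form on $U$.
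\end{enumerate}
\end{lemma}

\begin{proof}
For a matrix $Z_{0}$, let $d$ be the row vector of its diagonal entries and put $Z := Z_{0} - \one d$. Then $Z$ is hollow, and for $u \in U$ we have
\[
Zu = Z_{0}u - \one (du), \qquad Z^{*}u = Z_{0}^{*}u.
\]
For (i), let $Z_{0}$ act as $-o$ on $U$ and as zero on a complement of $U$ in $\F_{\ell}^{n}$.
Then for $u \in U$ we have $u^{\top}Z_{0}=0$ and so $Z_{0}^{*}u=0$.
Thus $o_{Z}(u)=0$ whenever the element $du \in \F_{\ell}[\Gamma]$ vanishes.

For (ii), take $Z_{0} \in M_{n}(\F_{\ell})$ such that the form $u'^{\top}Z_{0}u$ on $U$ has Gram matrix
$\left(\begin{smallmatrix} 0 & I \\ 0 & 0 \end{smallmatrix}\right)$ in some basis.
Then $u'^{\top}o_{Z}(u)$ has Gram matrix $\left(\begin{smallmatrix} 0 & I \\ \varepsilon I & 0 \end{smallmatrix}\right)$.
\end{proof}

\subsection{Specialising a matrix at the points of a grid}\label{subsec:specialising}
We keep $\Gamma$ and $\omega$ as above. Given positive integers $m_{1}, \dots, m_{N}$,
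let $Q$ be the disjoint union of sets $Q_{k,i}$ of cardinality $m_{k}$, where $1 \leq i \leq k \leq N$. Put
\[
X_{k} := Q_{k,1} \times \dots \times Q_{k,k}, \qquad X := X_{1} \times \dots \times X_{N}.
\]
We regard elements of $X_{k}$ and of $X$ as subsets of $Q$, of cardinality $k$ and $N(N+1)/2$ respectively.

Let $G$ be the elementary abelian $\ell$-group with basis $(\gamma_{q})_{q \in Q}$ and put $T_{q} := \gamma_{q}-1$.
The monomials $T^{\nu} = \prod_{q} T_{q}^{\nu_{q}}$ with $0 \leq \nu_{q} < \ell$ form a basis of the group ring of $G$.
For $z \in X_{k}$ we write $T^{z} := \prod_{q \in z} T_{q}$.
We extend $\omega$ to $\Gamma \times G$ by letting it be trivial on $G$.
For $x \in X$ let $\rho_{x}$ be the character of $G$ with $\rho_{x}(\gamma_{q})=\zeta$ for $q \in x$ and $\rho_{x}(\gamma_{q})=1$ for $q \notin x$.
If $D$ is a matrix over $R[\Gamma \times G]$, then $D(x)$ denotes the matrix over $R[\Gamma]$ obtained by applying $\rho_{x}$.

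The point of the next result is that its hypothesis involves only $D$ modulo $\lambda$, whereas its conclusion is a statement modulo $\lambda^{N+1}$.

\begin{prop}\label{prop:specialisation}
Let $t \geq 1$. There exist a positive multiple $n$ of $\ell$, positive integers $m_{1}, \dots, m_{N}$ and a hollow hermitian matrix
$H \in M_{n}(\F_{\ell}[\Gamma \times G])$, with entries in the ideal generated by the $T_{q}$, that have the following property.
Suppose that $D \in M_{n}(R[\Gamma \times G])$ satisfies $\overline{D} = sJ+H$ for some $s \in \F_{\ell}[\Gamma \times G]$.
Then there are a point $x \in X$, a free submodule $W \subset R^{n}$ of rank $2t$ and a non-degenerate bilinear form
$\beta: \overline{W} \times \overline{W} \rightarrow \F_{\ell}$ such that for all $u,u' \in W$ we have
\[
D(x)u \equiv 0 \bmod \lambda^{N} \qquad \textrm{and} \qquad u'^{\top}D(x)u = \lambda^{N}\beta(\overline{u}',\overline{u}).
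\]
\end{prop}

\begin{proof}
Put $r_{N} := 2t(2h+1)$, and put $r_{k} := (2h+1)(r_{k+1}+h)$ for $1 \leq k<N$. Let $n>r_{1}$ be a multiple of $\ell$
and let $V$ be the set of hollow matrices in $M_{n}(\F_{\ell}[\Gamma])$.
We choose the $m_{k}$ in increasing order of $k$.
Let $c_{k}$ be the number of functions from $X_{<k} := X_{1} \times \dots \times X_{k-1}$ to $M_{n}(R[\Gamma])$,
and let $m_{k}$ and $b_{k}: X_{k} \rightarrow V$ be given by Lemma \ref{lem:grid} with $\delta = c_{k}^{-k}$. Define
\[
H := \sum_{k=1}^{N} \sum_{z \in X_{k}} \left( b_{k}(z)T^{z} + (b_{k}(z)T^{z})^{*} \right).
\]
Since $T_{q}^{*} = -T_{q} + T_{q}^{2} - \cdots$ in $\F_{\ell}[G]$, every monomial in the summand indexed by $z$ has support exactly $z$.
Hence the coefficient of $T^{z}$ in $H$ is $b_{k}(z)+(-1)^{k}b_{k}(z)^{*}$.

Now let $D = \sum_{\nu} D_{\nu}T^{\nu}$ be as in the statement. For $1 \leq k \leq N$ consider the following assertion.
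\begin{enumerate}
\item[$(P_{k})$] For every $(z_{k}, \dots, z_{N}) \in X_{k} \times \dots \times X_{N}$ there are $z_{<k} \in X_{<k}$
and a free submodule $W \subset R^{n}$ of rank $r_{k}$ such that $\one^{\top}\overline{W}=0$ and
$D(z_{<k},z_{k}, \dots, z_{N})W \equiv 0 \bmod \lambda^{k}$.
\end{enumerate}
For every $x$, the reduction of $D(x)$ modulo $\lambda$ is a multiple of $J$. Since $n>r_{1}$, this proves $(P_{1})$.

Assume $(P_{k})$ and fix $z_{k+1}, \dots, z_{N}$. We view $D(x)$ as a function of $(z_{<k},z) \in X_{<k} \times X_{k}$.The value $\rho_{x}(T^{\nu})$ is $\lambda^{\sum_{q}\nu_{q}}$ if the support of $\nu$ is contained in $x$, and is zero otherwise.
Thus, among the monomials whose support meets each of $Q_{k,1}, \dots, Q_{k,k}$, only $T^{z}$ contributes to $D(x)$ modulo $\lambda^{k+1}$.
We group the other monomials according to the least $i$ such that their support does not meet $Q_{k,i}$. This gives
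\[
D(x) \equiv \lambda^{k}D_{z} + \sum_{i=1}^{k} f_{i}(z)(z_{<k}) \mod \lambda^{k+1},
\]
where $f_{i}(z)$ is a function from $X_{<k}$ to $M_{n}(R[\Gamma])$ that is independent of the $i$-th coordinate of $z$.
The map $(f_{1}, \dots, f_{k})$ takes at most $c_{k}^{k}$ values on $X_{k}$, and its fibres are cylinder intersections.
Its largest fibre $Y$ therefore satisfies $b_{k}(Y)=V$.

Apply $(P_{k})$ with $z_{k}$ equal to any one point of $Y$, to obtain $z_{<k}$ and $W$.
The matrix $\Psi := \sum_{i} f_{i}(z)(z_{<k})$ is the same for all $z \in Y$, and $\Psi W \equiv 0 \bmod \lambda^{k}$.
Define $o: \overline{W} \rightarrow \F_{\ell}[\Gamma]^{n}$ by $\Psi u \equiv \lambda^{k} o(\overline{u}) \bmod \lambda^{k+1}$.
As $J\overline{W}=0$, for all $z \in Y$ and $u \in W$ we have
\[
D(x)u \equiv \lambda^{k} \left( o(\overline{u}) + (b_{k}(z)+(-1)^{k}b_{k}(z)^{*})\overline{u} \right) \mod \lambda^{k+1},
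\]
and here $b_{k}(z)$ can be any hollow matrix.
If $k<N$, we apply Lemma \ref{lem:isotropic} to obtain a subspace of $\overline{W}$ of dimension $r_{k+1}+h$,
and then Lemma \ref{lem:correction} (i) gives $(P_{k+1})$.
If $k=N$, we apply Lemma \ref{lem:isotropic} to obtain a subspace of dimension $2t$,
and then Lemma \ref{lem:correction} (ii) gives the proposition.
\end{proof}

\section{Primes with prescribed residue symbols}\label{sec:symbols}

\subsection{Admissible elements}
Let $E/K$ be a finite Galois extension of number fields with group $\Delta$, and suppose that $\mu_{\ell^{2}} \subset E$. In particular, $E$ is totally imaginary.
Let $\omega: \Delta \rightarrow \F_{\ell}^{\times}$ be the cyclotomic character, and define the involution on $\F_{\ell}[\Delta]$ as in \S \ref{subsec:matrices}.
We fix an isomorphism $\mu_{\ell} \cong \F_{\ell}$.
Then each $\alpha \in E^{\times}$ has a Kummer character $\psi_{\alpha} \in \Hom(G_{E},\F_{\ell})$.
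If $\pi$ generates a prime ideal that is coprime to $\ell\alpha$, we write $[\alpha,\pi] \in \F_{\ell}$ for the value of $\psi_{\alpha}$ on a Frobenius element at $(\pi)$.
This is the $\ell$-th power residue symbol.

Let $S$ be a finite set of places of $K$ containing the infinite places, the places above $\ell$ and the places that ramify in $E$.

\begin{definition}
An algebraic integer $\alpha \in E$ is \emph{admissible} for $(E/K,S)$ if it is an $\ell$-th power at every place above $S$,
and if $(\alpha)$ is a prime ideal lying above a prime of $K$ that is not in $S$ and splits completely in $E$.
\end{definition}

Let $\alpha$ and $\alpha'$ be admissible elements that lie above distinct primes of $K$. We put
\[
\Lambda(\alpha',\alpha) := \sum_{\sigma \in \Delta} [\alpha,\sigma^{-1}\alpha']\,\sigma, \qquad
\Lambda(\alpha,\alpha) := \sum_{\sigma \neq 1} [\alpha,\sigma^{-1}\alpha]\,\sigma .
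\]
The power reciprocity law \cite[Chapter VI, \S 8]{Neu} gives
\[
[\alpha,\sigma^{-1}\alpha'] = [\sigma^{-1}\alpha',\alpha] = \omega(\sigma)^{-1}[\alpha',\sigma\alpha],
\]
and the same holds with $\alpha'=\alpha$ when $\sigma \neq 1$. Hence
\begin{equation}\label{eq:reciprocity}
\Lambda(\alpha',\alpha) = \Lambda(\alpha,\alpha')^{*} \qquad \textrm{and} \qquad \Lambda(\alpha,\alpha) = \Lambda(\alpha,\alpha)^{*}.
\end{equation}

\begin{lemma}\label{lem:one-more}
Let $\alpha_{1}, \dots, \alpha_{j}$ be admissible elements above distinct primes of $K$, where $j \geq 0$, and let $f_{1}, \dots, f_{j} \in \F_{\ell}[\Delta]$.
Then above infinitely many further primes of $K$ there is an admissible element $\alpha$ with $\Lambda(\alpha_{i},\alpha)=f_{i}$ for all $i$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the conditions on the residue symbols and the conditions at $S$ all follow from a single congruence
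$\alpha \equiv \alpha_{0} \bmod \mathfrak{m}$, with $\alpha_{0}$ coprime to $\mathfrak{m}$.
The ray class of $(\alpha_{0})$ modulo $\mathfrak{m}$ contains infinitely many primes of absolute degree one.
Each of these has a generator satisfying the congruence, and all but finitely many lie above primes that split completely in $E/K$.
\end{proof}

\subsection{Realising hermitian matrices}
We cannot prescribe $\Lambda(\alpha,\alpha)$, but the following substitute will suffice.

\begin{prop}\label{prop:linking}
Let $H \in M_{n}(\F_{\ell}[\Delta])$ be hollow and hermitian.
Then there are admissible elements $\alpha_{1}, \dots, \alpha_{n}$ above distinct primes of $K$ and an element $s \in \F_{\ell}[\Delta]$ such that
$(\Lambda(\alpha_{i},\alpha_{j}))_{i,j} = sJ+H$.
\end{prop}

\begin{proof}
For each $s \in \F_{\ell}[\Delta]$ we keep a list $(\alpha_{s,1}, \dots, \alpha_{s,j_{s}})$ of admissible elements, which is empty to begin with.
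As long as $j_{s}<n$ for all $s$, we use Lemma \ref{lem:one-more} to choose an admissible element $\alpha$ above a new prime of $K$ such that
\[
\Lambda(\alpha_{s,i},\alpha) = s + H_{i,j_{s}+1} \qquad \textrm{for all } s \textrm{ and all } i \leq j_{s}.
\]
We then append $\alpha$ to the list indexed by $\Lambda(\alpha,\alpha)$.
There are only finitely many lists, and so one of them eventually has length $n$.
For this list the required equality holds on and above the diagonal by construction, and below the diagonal by \eqref{eq:reciprocity}.
\end{proof}

\section{Cocycles with prescribed local behaviour}\label{sec:cocycles}

In this section, $F/K$ is a finite Galois extension of number fields with group $\Gamma$ of order $h$, and $\mu_{\ell^{2}} \subset F$.
Moreover, $S$ is a finite set of places of $K$ containing the infinite places, the places above $\ell$ and the places that ramify in $F$.
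For a set $\Sigma$ of places of $K$, we write $\Sigma_{F}$ for the set of places of $F$ above $\Sigma$.

\subsection{A presentation of the Galois group}
Let $\Sigma$ be a finite set of primes of $K$, each of which lies below an admissible element for $(F/K,S)$.
Let $\cG$ be the Galois group of the maximal pro-$\ell$ extension of $F$ that is unramified outside $S_{F} \cup \Sigma_{F}$.
For each $\fq \in \Sigma_{F}$ choose a decomposition group in $\cG$, and in it a generator $\tau_{\fq}$ of the inertia subgroup and a Frobenius element $y_{\fq}$.
The following is a variant of results of Koch \cite[Chapter 11]{Koc}.

\begin{lemma}\label{lem:presentation}
There is an integer $e_{1}$, depending only on $F$ and $S$, with the following property.
The group $\cG$ is a quotient $\cF/\cR$ of a finitely generated free pro-$\ell$ group $\cF$, a basis of which contains a lift of each $\tau_{\fq}$.
Denote these lifts, and any lifts of the $y_{\fq}$, by the same letters. Then $\cR$ is generated as a closed normal subgroup by the elements
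\begin{equation}\label{eq:tame-relators}
y_{\fq}\tau_{\fq}y_{\fq}^{-1}\tau_{\fq}^{-\Norm(\fq)}, \qquad \fq \in \Sigma_{F},
\end{equation}
together with at most $e_{1}$ further elements.
\end{lemma}

\begin{proof}
Every $\fq \in \Sigma_{F}$ is generated by an admissible element, whose Kummer character is ramified exactly at $\fq$.
Hence the $\tau_{\fq}$ are independent modulo the Frattini subgroup, and we can extend them to a minimal generating set of $\cG$.
For the resulting presentation, transgression identifies $H^{2}(\cG,\F_{\ell})$ with the dual of $\cR/\cR^{\ell}[\cR,\cF]$ (see \cite[Chapter III, \S 9]{NSW}).

The maximal pro-$\ell$ quotient of $G_{F_{\fq}}$ has a presentation with generators $\tau_{\fq},y_{\fq}$ and the single relator \eqref{eq:tame-relators}.
By the functoriality of transgression, a class in $H^{2}(\cG,\F_{\ell})$ that annihilates this relator is therefore trivial in $H^{2}(F_{\fq},\F_{\ell})$.
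It thus suffices to bound the dimension of the space of classes that are locally trivial on $\Sigma_{F}$.

Let $\widetilde{\cG}$ be the Galois group of the maximal extension of $F$ that is unramified outside $S_{F} \cup \Sigma_{F}$.
Inflation from $H^{2}(\cG,\F_{\ell})$ to $H^{2}(\widetilde{\cG},\F_{\ell}) \cong H^{2}(\widetilde{\cG},\mu_{\ell})$ is injective.
Moreover, by \cite[Chapter VIII, \S 3]{NSW} there is an exact sequence
\[
\Cl(F)/\ell \longrightarrow H^{2}(\widetilde{\cG},\mu_{\ell}) \longrightarrow \bigoplus_{v \in S_{F} \cup \Sigma_{F}} \mathrm{Br}(F_{v})[\ell].
\]
We may therefore take $e_{1} = \dim_{\F_{\ell}} \Cl(F)/\ell + |S_{F}|$.
\end{proof}

\subsection{Construction of the character}
The next result contains the arithmetic input of this article. It makes no reference to abelian varieties.

\begin{theorem}\label{thm:cocycles}
Let $r \geq 1$. Then there exist
\begin{itemize}
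\item a character $\chi: G_{K} \rightarrow \langle \zeta \rangle$ of order $\ell$ that is locally trivial at every place in $S$;
\item admissible elements $a_{1}, \dots, a_{n}$ for $(F/K,S)$ above distinct primes $p_{1}, \dots, p_{n}$ of $K$, at each of which $\chi$ is ramified;
\item Frobenius elements $y_{i} \in \ker \chi$ at places of $\overline{K}$ above $(a_{i})$, and lifts $\tilde{g} \in G_{K}$ of the elements $g \in \Gamma$;
\item a free submodule $W \subset R^{n}$, a bilinear form $\beta: \overline{W} \times \overline{W} \rightarrow \F_{\ell}$ of rank at least $r$,
and an $R$-linear map $u \mapsto w_{u}$ from $W$ to the module of $1$-cocycles $G_{F} \rightarrow R(\chi)$
\end{itemize}
such that the following statements hold for all $u,u' \in W$.
\begin{enumerate}
\item[(i)] Let $v \notin \{ p_{1}, \dots, p_{n} \}$ be a place of $K$. Then either $w_{u}$ is locally trivial at all places above $v$,
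or $v \notin S$ and both $\chi$ and $w_{u}$ are unramified above $v$.
\item[(ii)] We have $w_{u} \equiv \sum_{j} u_{j}\psi_{a_{j}} \bmod \lambda$.
\item[(iii)] There are elements $\Theta_{i}(u) \in \F_{\ell}[\Gamma]$ such that
\[
\sum_{g \in \Gamma} w_{u}(\tilde{g}^{-1}y_{i}\tilde{g})\, g = \lambda^{N}\Theta_{i}(u)
\qquad \textrm{and} \qquad \sum_{i=1}^{n} \overline{u}'_{i}\,\Theta_{i}(u) = \beta(\overline{u}',\overline{u}).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $e_{2}$ be the sum over $v \in S_{F}$ of $\dim H^{1}(F_{v},\F_{\ell})$, which is the number of generators of the maximal pro-$\ell$ quotient of $G_{F_{v}}$. Put
\[
e := e_{1}+e_{2}+hN(N+1).
\]
Let $n$, $m_{1}, \dots, m_{N}$ and $H$ be given by Proposition \ref{prop:specialisation} with $t=r+e$, where $\omega$ is the cyclotomic character.
We use the notation of \S \ref{subsec:specialising}.

We first realise the grid by primes.
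By Lemma \ref{lem:one-more} we may identify $Q$ with a set of primes of $K$ such that each $q \in Q$ lies below an admissible element $\pi_{q}$ for $(F/K,S)$.
The character $\theta_{q} := \cor_{F/K}\psi_{\pi_{q}}$ of $G_{K}$ is ramified exactly at $q$ and is locally trivial on $S$.
Let $L/K$ be the extension cut out by all the $\theta_{q}$.
We identify $\Gal(L/K)$ with $G$ in such a way that the bases $(\gamma_{q})$ and $(\theta_{q})$ are dual; the inertia group at $q$ is then $\langle \gamma_{q} \rangle$.
Put $E := FL$. Since $F/K$ is unramified at the primes in $Q$, we have $\Gal(E/K) = \Gamma \times G$.
We choose the lifts $\tilde{g}$ so that they act trivially on $L$.

Next, we apply Proposition \ref{prop:linking} to $(E/K,S \cup Q)$ and $H$.
This gives $s \in \F_{\ell}[\Gamma \times G]$ and elements $\alpha_{1}, \dots, \alpha_{n}$ of $E$ above primes $p_{1}, \dots, p_{n}$ of $K$.
The norms $a_{j} := \Norm_{E/F}(\alpha_{j})$ are admissible for $(F/K,S)$.
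Since $\psi_{\alpha_{i}}$ is ramified at $(\alpha_{i})$, we can choose a Frobenius element $y_{i} \in G_{E}$ at a place above $(\alpha_{i})$ with $\psi_{\alpha_{i}}(y_{i})=0$.
For any lifts $\tilde{\sigma} \in G_{K}$ of the elements $\sigma \in \Gamma \times G$, we then have
\begin{equation}\label{eq:linking}
\sum_{\sigma \in \Gamma \times G} \psi_{\alpha_{j}}(\tilde{\sigma}^{-1}y_{i}\tilde{\sigma})\,\sigma = s+H_{ij} \qquad \textrm{for all } i,j.
\end{equation}
Put $\theta := \sum_{j} \cor_{E/K}\psi_{\alpha_{j}}$ and $\chi_{0} := \zeta^{\theta}$.
By \eqref{eq:linking}, $\theta(y_{i})$ is the augmentation of $ns + \sum_{j}H_{ij}$, which is zero.
Hence for every $x \in X$ the character $\chi_{x} := \chi_{0}\rho_{x}$ of $G_{K}$ is trivial on each $y_{i}$.
It is also locally trivial on $S$, and it is ramified exactly at $p_{1}, \dots, p_{n}$ and at the primes in $x$.

We now apply Lemma \ref{lem:presentation} with $\Sigma = Q \cup \{ p_{1}, \dots, p_{n} \}$.
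At the prime $\fq = (g^{-1}a_{i})$ we use the Frobenius element $\tilde{g}^{-1}y_{i}\tilde{g}$, and we denote its lift to $\cF$ by $y_{i,g}$.
Let $\kappa_{j}: G_{F} \rightarrow \F_{\ell}[G]$ be a cocycle that corresponds to $\psi_{\alpha_{j}}$ under Shapiro's lemma.
It factors through $\cG$, its augmentation is $\cor_{E/F}\psi_{\alpha_{j}} = \psi_{a_{j}}$, and
\[
\kappa_{j}(y) = \sum_{\gamma \in G} \psi_{\alpha_{j}}(\tilde{\gamma}^{-1}y\tilde{\gamma})\,\gamma \qquad \textrm{for } y \in G_{E}.
\]
If $\fq$ lies above $q \in Q$, this formula shows that the restriction of $\kappa_{j}$ to the inertia group at $\fq$ factors through $\langle \gamma_{q} \rangle$.
Since $\F_{\ell}[G]$ is free over $\F_{\ell}[\langle \gamma_{q} \rangle]$, it follows that $\kappa_{j}(\tau_{\fq}) \in T_{q}\F_{\ell}[G]$.

Let $\cF$ act on $R[G]$ via the product of $\chi_{0}$ and the map $\cF \rightarrow G$.
As $\cF$ is free, we can lift $\kappa_{j}$ to a cocycle $D_{j}: \cF \rightarrow R[G]$ by lifting its values on the basis.
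We do this in such a way that
\begin{equation}\label{eq:lift}
D_{j}(\tau_{\fq}) \in T_{q}R[G] \qquad \textrm{whenever } \fq \textrm{ lies above } q \in Q.
\end{equation}
Define $D \in M_{n}(R[\Gamma \times G])$ by $D_{ij} := \sum_{g} D_{j}(y_{i,g})\,g$.
Then $\overline{D}=sJ+H$ by \eqref{eq:linking}.
Let $x$, $W$ and $\beta$ be given by Proposition \ref{prop:specialisation}. Put $\chi := \chi_{x}$, and for $u \in W$ put
\[
w_{u} := \sum_{j} u_{j} (\rho_{x} \circ D_{j}): \cF \longrightarrow R(\chi).
\]
These are cocycles on $\cF$ that satisfy (ii). They also satisfy (iii), because the sum $\sum_{g} w_{u}(y_{i,g})g$ is the $i$-th entry of $D(x)u$.

We now require $w_{u}$ to vanish on the following elements of $\cF$:
the further relators of Lemma \ref{lem:presentation};
lifts of a minimal set of generators of one decomposition group for each place in $S_{F}$;
and $\tau_{\fq}$ and $y_{\fq}$ for each $\fq$ above one of the $N(N+1)/2$ primes in $x$.
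These are at most $e$ linear conditions on $u$.
We can thus replace $W$ by a free submodule of rank at least $2t-e$ on which they hold.
The restriction of $\beta$ then has rank at least $2t-2e \geq r$.

It remains to show that the homomorphism $\varphi := (w_{u},\chi): \cF \rightarrow R \rtimes \langle \zeta \rangle$ is trivial on the relators \eqref{eq:tame-relators}.
Note that $\Norm(\fq) \equiv 1 \bmod \ell$. There are three cases.
If $\fq$ lies above $q \in Q \setminus x$, then $\varphi(\tau_{\fq})=1$ by \eqref{eq:lift}.
If $\fq$ lies above $q \in x$, then $\varphi(\tau_{\fq})$ and $\varphi(y_{\fq})$ both lie in $\langle \zeta \rangle$.
If $\fq$ lies above $p_{i}$, then $\varphi(y_{\fq})$ lies in the central subgroup $\lambda^{N}R$,
and $\varphi(\tau_{\fq})$ has order $\ell$ because $\chi(\tau_{\fq}) \neq 1$.
In each case $\varphi$ is trivial on the relator.
Hence $w_{u}$ factors through $\cG$, and so it defines a cocycle on $G_{F}$.
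Finally, $w_{u}$ is locally trivial above $S \cup x$ and unramified above $Q \setminus x$, which gives (i).
\end{proof}

\begin{remark}
It is essential that $e$ does not depend on $n$ or on the size of the grid.
This is why we use a grid, each point of which involves only $N(N+1)/2$ primes, rather than the set of all characters of $G$.
\end{remark}

\section{Tate--Shafarevich groups of twists}\label{sec:sha}

\subsection{Twists and duality}\label{subsec:twists}
Let $A$ be an abelian variety over a number field $K$ and let $\chi: G_{K} \rightarrow \langle \zeta \rangle$ be a character of order $\ell$.
The twist $A^{\chi} := \Z[\zeta](\chi) \otimes A$ is an abelian variety over $K$ of dimension $(\ell-1)\dim A$ with an action of $\Z[\zeta]$ (see \cite{MRS}).
For $\ell=2$ it is the usual quadratic twist.
It has good reduction wherever $A$ has good reduction and $\chi$ is unramified.

Put $B := A^{\chi}$. For each $k \geq 1$ we have
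\[
B[\lambda^{k}] \cong T_{\ell}(A) \otimes_{\Z_{\ell}} (\cO/\lambda^{k})(\chi).
\]
Under these isomorphisms, the map $\lambda: B[\lambda^{k+1}] \rightarrow B[\lambda^{k}]$ corresponds to reduction,
and the inclusion of $B[\lambda] \cong A[\ell]$ into $B[\lambda^{k+1}]$ corresponds to multiplication by $\lambda^{k}$.
Since the different of $\Z[\zeta]$ is principal, the lattice $\Z[\zeta](\chi)$ is isomorphic to its contragredient.
Hence $B' := (A^{\vee})^{\chi}$ is isomorphic to $B^{\vee}$, in such a way that the dual of $\zeta$ is $\zeta^{-1}$.

The dual of the isogeny $\lambda^{k}$ of $B'$ thus has kernel $B[\lambda^{k}]$, and there is a perfect Weil pairing between $B[\lambda^{k}]$ and $B'[\lambda^{k}]$.
For a place $v$ of $K$, let $\delta_{k}: B'(K_{v}) \rightarrow H^{1}(K_{v},B'[\lambda^{k}])$ be the Kummer map; note that $\delta_{1} = \lambda^{k-1}\delta_{k}$.
Tate's local pairing $\langle -,- \rangle_{v}: H^{1}(K_{v},B) \times B'(K_{v}) \rightarrow \Q/\Z$ has the following property (see \cite[Chapter I, \S 3]{Mil}).
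If $\xi \in H^{1}(K_{v},B)$ is the image of $\eta \in H^{1}(K_{v},B[\lambda^{k}])$, then
\begin{equation}\label{eq:tate}
\langle \xi, P \rangle_{v} = \inv_{v}(\eta \cup \delta_{k}P) \qquad \textrm{for all } P \in B'(K_{v}).
\end{equation}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $K$ be a number field, let $S$ be a finite set of places of $K$ and let $\mathcal{A}$ be a finite set of non-zero abelian varieties over $K$.
Let $\ell$ be a prime and let $N,r \geq 1$.
Then there are infinitely many characters $\chi: G_{K} \rightarrow \langle \zeta \rangle$ of order $\ell$, locally trivial on $S$, with the following property.
For every $A \in \mathcal{A}$, the group $\Sha(A^{\chi}/K)$ contains an $\cO$-module that is isomorphic to $(\cO/\lambda^{N})^{r}$
and intersects the maximal divisible subgroup trivially.
\end{theorem}

\begin{proof}
It suffices to find one such character, since we can exclude any character already found by adding one of its ramified primes to $S$.
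Let $F/K$ be a finite Galois extension over which $\mu_{\ell^{2}}$, $A[\ell^{N+2}]$ and $A^{\vee}[\ell^{N+2}]$ are rational for all $A \in \mathcal{A}$.
Enlarge $S$ so that it is as in \S \ref{sec:cocycles} and contains all places of bad reduction of the members of $\mathcal{A}$.
We apply Theorem \ref{thm:cocycles} and use its notation.

Fix $A \in \mathcal{A}$ and let $B$ and $B'$ be as in \S \ref{subsec:twists}.
Choose $P \in T_{\ell}(A)$ and $P' \in T_{\ell}(A^{\vee})$ whose images $\overline{P} \in B[\lambda]$ and $\overline{P}{}' \in B'[\lambda]$
have non-zero Weil pairing $(\overline{P},\overline{P}{}') \in \mu_{\ell} \cong \F_{\ell}$. For $u \in W$ put
\begin{align*}
c_{u} &:= \cor_{F/K}(P \otimes w_{u}) \in H^{1}(K,B[\lambda^{N+1}]), \\
c'_{u} &:= \cor_{F/K}(P' \otimes w_{u}) \in H^{1}(K,B'[\lambda^{N+1}]).
\end{align*}
Let $\xi_{u} \in H^{1}(K,B)$ and $\xi'_{u} \in H^{1}(K,B')$ be the images of these classes.

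We first compute the local components of $\xi_{u}$. Let $v \notin \{ p_{1}, \dots, p_{n} \}$.
By Theorem \ref{thm:cocycles} (i), either $c_{u}$ is trivial at $v$, or $c_{u}$ is unramified at $v$ and $B$ has good reduction at $v$.
In both cases $\xi_{u}$ is trivial at $v$ (for the second, see \cite[Chapter I, Proposition 3.8]{Mil}).

Now let $v=p_{i}$, and identify $G_{K_{v}}$ with the decomposition group used to define $y_{i}$.
Since $v$ splits completely in $F$, this group acts on $B[\lambda^{N+2}]$ via $\chi$, and $c_{u}$ is represented on it by the cocycle
\[
c(y) = \sum_{g \in \Gamma} \tilde{g} \left( P \otimes w_{u}(\tilde{g}^{-1}y\tilde{g}) \right).
\]
By Theorem \ref{thm:cocycles} (iii) we have $c(y_{i}) = \Theta_{i}(u)\overline{P} \in B[\lambda]$.
Let $\tau \in G_{K_{v}}$ lift a generator of the tame inertia group.
As $\chi(\tau) \neq 1$, there is a point $P_{0} \in B[\lambda^{N+2}]$ with $(\tau-1)P_{0} = c(\tau)$, and $(y_{i}-1)P_{0}=0$ because $\chi(y_{i})=1$.
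Subtracting the coboundary of $P_{0}$, we see that the localisation of $\xi_{u}$ at $p_{i}$ is the image of the unramified homomorphism
\[
\eta_{i}(u) \in H^{1}(K_{v},B[\lambda]) \qquad \textrm{given by} \qquad y_{i} \mapsto \Theta_{i}(u)\overline{P}.
\]
In particular, $\lambda\xi_{u} \in \Sha(B/K)$. By the same argument, $\lambda\xi'_{u} \in \Sha(B'/K)$.

We claim that for $u \in W$ we have
\begin{equation}\label{eq:claim}
\lambda^{N}\xi_{u} \in \lambda^{N}\Sha(B/K) \quad \Longrightarrow \quad \beta(\overline{u}',\overline{u})=0 \textrm{ for all } u' \in W.
\end{equation}
Suppose that $\lambda^{N}\xi_{u} = \lambda^{N}\xi_{0}$ with $\xi_{0} \in \Sha(B/K)$.
Then $\xi_{u}-\xi_{0}$ has the same localisations as $\xi_{u}$, and it is the image of a class $\tilde{c} \in H^{1}(K,B[\lambda^{N}])$.
The class $\lambda c'_{u'} \in H^{1}(K,B'[\lambda^{N}])$ maps into $\Sha(B'/K)$,
and so its localisation at each place $v$ is of the form $\delta_{N}P_{v}$ with $P_{v} \in B'(K_{v})$.
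The local invariants of the Brauer class $\tilde{c} \cup \lambda c'_{u'}$ sum to zero.
Applying \eqref{eq:tate}, first with $k=N$ and then with $k=1$, we obtain
\[
0 = \sum_{v} \langle \xi_{u},P_{v} \rangle_{v} = \sum_{i=1}^{n} \inv_{p_{i}} \left( \eta_{i}(u) \cup \lambda^{N}c'_{u'} \right),
\]
where $\lambda^{N}c'_{u'}$ is regarded as a class in $H^{1}(K,B'[\lambda])$.
By Theorem \ref{thm:cocycles} (ii), the localisation of this class at $p_{i}$ is the sum of $\overline{u}'_{i}\,\psi_{a_{i}}\overline{P}{}'$ and an unramified class.
The cup product of two unramified classes vanishes, and $a_{i}$ is a uniformiser at the chosen place.
Hence, up to a sign that does not depend on $i$, the $i$-th invariant is
$\frac{1}{\ell}\overline{u}'_{i}\,(\Theta_{i}(u)\overline{P},\overline{P}{}')$.
Summing over $i$ and using Theorem \ref{thm:cocycles} (iii) gives $\beta(\overline{u}',\overline{u})\,(\overline{P},\overline{P}{}')=0$ in $\F_{\ell}$.
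This proves \eqref{eq:claim}.

Since $\beta$ has rank at least $r$, there is a free submodule $W_{0} \subset W$ of rank $r$ such that $\overline{W}_{0}$ intersects the right kernel of $\beta$ trivially.
The map $u \mapsto \lambda\xi_{u}$ induces an $\cO$-linear map
\[
(\cO/\lambda^{N})^{r} \cong W_{0}/\lambda^{N}W_{0} \longrightarrow \Sha(B/K)[\ell^{\infty}].
\]
A non-zero element of the socle of the left-hand side is sent to $\lambda^{N}\xi_{u}$ for some $u \in W_{0}$ with $\overline{u} \neq 0$.
By \eqref{eq:claim} this element does not lie in $\lambda^{N}\Sha(B/K)$, and so it does not lie in the maximal divisible subgroup.
Hence the map is injective, and it remains so modulo that subgroup.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Quadratic twists}

\begin{corollary}\label{cor:quadratic}
Let $A$ be a non-zero abelian variety over a number field $K$ and let $M$ be a finite abelian $2$-group.
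Then there are infinitely many $d \in K^{\times}/K^{\times 2}$ such that $M$ embeds into $\Sha(A^{d}/K)$.
Moreover, the image of $d$ in $K_{v}^{\times}/K_{v}^{\times 2}$ may be prescribed at any finite set of places $v$.
In particular, $\Sha(A^{d}/K)[2]$ is unbounded as $d$ varies.
\end{corollary}

\begin{proof}
Let $S$ be the given set of places. By weak approximation there is an element $d_{0} \in K^{\times}$ with the prescribed images.
Choose $N$ and $r$ such that $M$ embeds into $(\Z/2^{N})^{r}$, and apply Theorem \ref{thm:main} with $\ell=2$ and $\mathcal{A} = \{ A^{d_{0}} \}$.
\end{proof}

\subsection{Cyclic extensions of prime degree}

\begin{corollary}\label{cor:cyclic}
Let $A$ be a non-zero abelian variety over a number field $K$, let $\ell$ be a prime and let $M$ be a finite abelian $\ell$-group.
Then there are infinitely many cyclic extensions $L/K$ of degree $\ell$ such that $M$ embeds into $\Sha(A/L)$.
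These may be chosen to split completely at any given finite set of places.
\end{corollary}

\begin{proof}
Suppose that $M$ embeds into $(\Z/\ell^{k})^{r}$.
Let $\chi$ be given by Theorem \ref{thm:main} with $N=(k+1)(\ell-1)$, so that $\Sha(A^{\chi}/K)$ has a subgroup $M_{1} \cong (\Z/\ell^{k+1})^{r}$.
Let $L/K$ be the extension cut out by $\chi$.
Multiplication by $\ell$ on $\Z[\zeta](\chi)$ factors through $\Z[\Gal(L/K)]$.
Hence multiplication by $\ell$ on $A^{\chi}$ factors through the Weil restriction of $A$ from $L$ to $K$, whose Tate--Shafarevich group is $\Sha(A/L)$.
The image of $M_{1}$ in $\Sha(A/L)$ is therefore a finite abelian group with quotient $\ell M_{1} \cong (\Z/\ell^{k})^{r}$,
and so it also has a subgroup isomorphic to $(\Z/\ell^{k})^{r}$.
\end{proof}

\begin{remark}
Our method gives neither the density of the characters in Theorem \ref{thm:main} nor the full structure of the $\ell$-primary part of $\Sha(A^{\chi}/K)$.
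It also gives no information about the $p$-primary part for $p \neq \ell$.
In particular, it does not address the question of whether every prime is the order of an element in the Tate--Shafarevich group of some elliptic curve over $\Q$ (see \cite[\S 1]{FS}).
\end{remark}

\end{document}
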